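\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{MainTheorem}{Main Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Discussion}[Theorem]{Discussion}
\numberwithin{equation}{section}

\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\perfd}{\mathrm{perfd}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ev}{\operatorname{ev}}
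\newcommand{\rk}{\operatorname{rk}}

\begin{document}

\title[Independence of perfectoid signature]
{Parameter independence of perfectoid signature and perfectoid Hilbert--Kunz multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the perfectoid signature and the perfectoid Hilbert--Kunz multiplicity of a complete local domain of mixed characteristic do not depend on the system of parameters used to define them. This settles a conjecture of Cai, Lee, Ma, Schwede and Tucker. The proof uses the reduction modulo $p$ of a tower of regular local rings to bound normalized lengths by a valuation, and it describes both invariants by ordinary lengths of modules over large finite extensions. As applications, we show that perfectoid Hilbert--Kunz multiplicity is upper semicontinuous, and that perfectoid signature does not decrease under localization and is lower semicontinuous at Gorenstein points.
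\end{abstract}

\maketitle

\section{Introduction}

Let $(R,\fm)$ be a complete local domain of mixed characteristic $(0,p)$ with perfect residue field $k$. A system of parameters $\underline{x}=p,x_2,\ldots,x_d$ makes $R$ finite over $A=W(k)[[x_2,\ldots,x_d]]$. Let $A_\infty$ be the $p$-adic completion of $A[p^{1/p^\infty},x_2^{1/p^\infty},\ldots,x_d^{1/p^\infty}]$, let $\lambda$ be Faltings' normalized length over $A_\infty$, and let $T=(R\otimes_AA_\infty)_{\perfd}$ be the perfectoidization of Bhatt and Scholze. Cai, Lee, Ma, Schwede and Tucker~\cite{CLMST} define the \textit{perfectoid Hilbert--Kunz multiplicity} of an $\fm$-primary ideal $J$ and the \textit{perfectoid signature} of $R$ by
$$
e^{\underline x}_{\perfd}(J)=\lambda(T/JT),\qquad s^{\underline x}_{\perfd}(R)=\lambda(T/I_\infty),
$$
where $I_\infty$ consists of those $t\in T$ for which the map $R\to T$, $1\mapsto t$, does not split. In characteristic $p$ the same construction gives Hilbert--Kunz multiplicity and $F$-signature. In mixed characteristic these numbers detect regularity and extended plus closure, and they bound local \'etale fundamental groups. However, both the ring $T$ and the function $\lambda$ change with $\underline x$. The following problem is posed in the last section of~\cite{CLMST}.

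\begin{Conjecture}[Cai, Lee, Ma, Schwede, Tucker]
\label{conj}
The numbers $e^{\underline x}_{\perfd}(J)$ and $s^{\underline x}_{\perfd}(R)$ depend neither on $A$ nor on $\underline x$.
\end{Conjecture}

This is verified in~\cite{CLMST} for regular rings, for the multiplicity of parameter ideals, and for the signature of finite quotient singularities of order prime to $p$. The general case is recorded as open in the recent paper~\cite{Pairs}. The closest general result comes from the proof of Serre's positivity conjecture~\cite{OA},~\cite{Ma}. By descent in $K$-theory, the normalized Euler characteristic of $F\otimes_RT$, for a perfect complex $F$ with homology of finite length, is the Dutta multiplicity of $F$, and so it is independent of $\underline x$ (see the proof of \cite[Theorem 2.2]{Ma}). That result concerns alternating sums, whereas Conjecture~\ref{conj} concerns the length of a single cokernel.

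We prove the conjecture in a more general form. The chain of rings $A[\underline x^{1/p^n}]$ may be replaced by any \textit{tower} in the sense of Definition~\ref{tower}, and the residue field need only be $F$-finite, that is, of finite degree over its subfield of $p$-th powers. Both extensions are needed when one localizes.

\begin{MainTheorem}
Let $R$ be a reduced, equidimensional, $p$-torsion free complete local ring with $F$-finite residue field of characteristic $p$. Then the perfectoid signature of $R$ and the perfectoid Hilbert--Kunz multiplicities of its $\fm$-primary ideals are independent of the tower. In particular, Conjecture~\ref{conj} holds.
\end{MainTheorem}

We may therefore write $s_{\perfd}(R)$ and $e_{\perfd}(R)=e_{\perfd}(\fm)$. For a prime $Q$ containing $p$, the invariants of $R_Q$ are by definition those of its completion. In characteristic $p$, semicontinuity is due to Smirnov~\cite{Sm} for Hilbert--Kunz multiplicity and to Polstra~\cite{Po} for $F$-signature. We obtain the following counterpart.

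\begin{MainTheorem}
Let $R$ be a complete local domain of mixed characteristic with $F$-finite residue field, and let $Q$ range over $V(p)\subseteq\operatorname{Spec}R$. Then:
\begin{enumerate}
\item[$\mathrm{(1)}$]
$Q\mapsto e_{\perfd}(R_Q)$ is upper semicontinuous, and in particular $e_{\perfd}(R_Q)\le e_{\perfd}(R)$;
\item[$\mathrm{(2)}$]
$Q\mapsto s_{\perfd}(R_Q)$ is lower semicontinuous at every $Q$ such that $R_Q$ is Gorenstein;
\item[$\mathrm{(3)}$]
$s_{\perfd}(R_Q)\ge s_{\perfd}(R)$ for every $Q$.
\end{enumerate}
\end{MainTheorem}

Our setting resembles that of Shimomoto's construction of weakly almost Cohen--Macaulay algebras~\cite{Sh2}. He attaches to the chain $A[\underline x^{1/p^n}]$ a regular local ring of characteristic $p$, its small Fontaine ring, moves the problem to that characteristic, and measures the errors by a valuation. Such a ring describes our towers modulo $p$, and we use this description to bound normalized lengths by valuations of determinants. Together with almost purity and Izumi's theorem, this shows that a module of finite length over a large finite extension of $R$ behaves like a direct sum of copies of a truncation of $T$, as soon as it is nearly free over a truncation of a high stage of the tower (Theorem~\ref{criterion}). Any second tower supplies such modules, and so the two towers give the same numbers.

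\section{Preliminaries}

A complete Noetherian local ring is called \textit{admissible} if it is reduced, equidimensional and $p$-torsion free, and its residue field is $F$-finite of characteristic $p$. We write $\ell$ for length, $e(-)$ for Hilbert--Samuel multiplicity, and $R^+$ for the absolute integral closure of a domain $R$. The \textit{diagonal ideal} of $U\otimes_\Lambda U$ is the kernel of the multiplication map $\mu$ to $U$.

\begin{Definition}[tower]
\label{tower}
A \textit{tower} $A_\bullet$ is a chain $A=A_0\subseteq A_1\subseteq\cdots$ of module-finite extensions of admissible regular local rings of dimension $d$ with the following property. There are elements $\varpi_n\in A_n$ with $\varpi_{n+1}^p=\varpi_n$ and $\varpi_0^\nu=p$ for some $\nu\ge1$, and there are isomorphisms
$$
A_n/pA_n\simeq B^{1/p^n}/(t_1^\nu),\qquad \varpi_n\mapsto t_1^{1/p^n},\qquad B=k[[t_1,\ldots,t_d]],
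$$
compatible with the inclusions. We call $A_\bullet$ a \textit{tower under $R$} if $A\subseteq R$ is module-finite.
\end{Definition}

Each $A_{n+1}$ is free over $A_n$, and the shifted chain $A_{n+\bullet}$ is again a tower. The $p$-adic completion $A_\infty$ of $\bigcup A_n$ is perfectoid, since it is $p$-torsion free and Frobenius induces $A_\infty/\varpi_1^\nu\simeq A_\infty/p$.

\begin{Example}
\label{global}
Let $\cA$ be a Noetherian domain of characteristic zero such that $\cA/p\cA$ is a regular domain with a finite $p$-basis. Let $x_1,\ldots,x_m\in\cA$ lift this basis, and put
$$
\cA_n=\cA[X_0,\ldots,X_m]/(X_0^{p^n}-p,\ X_1^{p^n}-x_1,\ldots,X_m^{p^n}-x_m).
$$
Then $\cA_n/p\simeq(\cA/p)^{1/p^n}[X_0]/(X_0^{p^n})$. Hence the $p$-adic completion $\cA_\infty$ of $\varinjlim\cA_n$ is perfectoid, and for each prime $\fq\ni p$ the rings $\cA_n\otimes_\cA\widehat{\cA_\fq}$ form a tower. This applies to power series rings over a Cohen ring of an $F$-finite field. So every admissible ring has a tower under it, and the chains used in~\cite{CLMST} are towers.
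\end{Example}

An $A_\infty$-module is called \textit{torsion} if each of its elements is killed by a power of $\fm_A$. For an $A_n$-module $X$ of finite length, one sets
$$
\lambda(X\otimes_{A_n}A_\infty)=p^{-nd}\,\ell_{A_n}(X).
$$
This is extended to finitely generated torsion modules by an infimum over finitely presented modules mapping onto them, and then to all torsion modules by a supremum over finitely generated submodules. The function $\lambda$ is additive in short exact sequences and takes directed unions to suprema. See \cite{Fa}, \cite{Sh1}, \cite[\S14.5]{GR2} and \cite[\S2.2]{CLMST}; the construction uses only that $A_n\to A_{n+1}$ is flat and local with closed fiber of length $p^d$. For torsion elements $y_1,\ldots,y_m$, these properties give
\begin{equation}
\label{limit}
\lambda\Big(\sum A_\infty y_i\Big)=\lim_{n\to\infty}p^{-nd}\,\ell_{A_n}\Big(\sum A_ny_i\Big).
\end{equation}

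A torsion module $Y$ is \textit{null} if $\lambda(Y)=0$. A map $f$ is an \textit{$\epsilon$-isomorphism} if $\lambda(\ker f)+\lambda(\coker f)\le\epsilon$. Let $(R,\fm)$ be a finite local $A$-algebra and $M$ an $R$-module of finite length. If $f$ is an $R\otimes_AA_\infty$-linear $\epsilon$-isomorphism, then $M\otimes_Rf$ is a $c\epsilon$-isomorphism, where $c$ depends only on a presentation of $M$. Also, a composition series gives $\lambda(M\otimes_RY)\le\ell_R(M)\lambda(Y/\fm Y)$ for any $R\otimes_AA_\infty$-module $Y$. We use both facts freely.

The next theorem collects results from \cite[\S\S8, 10]{BS}, in particular Corollary 8.12 and Theorems 10.9 and 10.11 there. Part (3) is the almost purity theorem, with ``almost finite projective'' and ``almost unramified'' written out as in \cite[\S\S2.4, 3.1]{GR1}.

\begin{Theorem}[Bhatt, Scholze]
\label{BS}
Let $\Lambda$ be a perfectoid ring, let $g\in\Lambda$, and let $U$ be a finite and finitely presented $\Lambda$-algebra.
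\begin{enumerate}
\item[$\mathrm{(1)}$]
There is an initial perfectoid $U$-algebra $U_{\perfd}$. Its formation commutes with finite products and with $p$-completed base change along maps of perfectoid rings. Every perfectoid ring embeds in a product of perfectoid domains.
\item[$\mathrm{(2)}$]
The ideal $\fd=\ker(\Lambda\to(\Lambda/g)_{\perfd})$ satisfies $\fd\subseteq\fd^2+p^N\Lambda$ for all $N$. If $U\to U'$ is a map of such algebras that is bijective after inverting $g$, then $\fd$ kills the kernel and cokernel of $U_{\perfd}\to U'_{\perfd}$.
\item[$\mathrm{(3)}$]
Suppose that $U[1/g]$ is \'etale over $\Lambda[1/g]$, and put $T=U_{\perfd}$. For all $h\in\fd$ and $N\ge1$, there are finitely many $c_j\in T$ and $\Lambda$-linear maps $\varphi_j:T\to\Lambda/p^N$ with
\begin{equation}
\label{dual}
ht\equiv\sum_j\varphi_j(t)c_j\pmod{p^NT}\qquad\text{for all }t\in T.
\end{equation}
There is also an element $\xi\in(T\otimes_\Lambda T)/p^N$, killed by the diagonal ideal, with $\mu(\xi)=h$.
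\end{enumerate}
\end{Theorem}

\begin{Theorem}[Izumi's theorem; Rees~\cite{Re}, see also~\cite{HS}]
\label{Rees}
Let $(R,\fm)$ be a complete local domain of dimension $d$. Let $w,w'$ be discrete rank one valuations of its fraction field, centered at $\fm$, whose residue fields have transcendence degree $d-1$ over $R/\fm$. Then $w'\le Cw$ on $R$ for some constant $C$.
\end{Theorem}

\begin{Definition}
Let $A_\bullet$ be a tower under an admissible ring $(R,\fm,\kappa)$, let $k$ be the residue field of $A$, and put $T=T(R)=(R\otimes_AA_\infty)_{\perfd}$. Let $u$ generate the socle of the injective hull $E$ of $\kappa$. For an $R$-module $M$ of finite length, set
$$
L_{A_\bullet}(M)=\frac{\lambda(M\otimes_RT)}{[\kappa:k]},\qquad
s_{A_\bullet}(R)=\frac{\lambda(u\otimes T)}{[\kappa:k]},
$$
where $u\otimes T$ is taken inside $E\otimes_RT$. We call $L_{A_\bullet}(R/J)$ the perfectoid Hilbert--Kunz multiplicity of $J$, and $s_{A_\bullet}(R)$ the perfectoid signature, with respect to $A_\bullet$.
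\end{Definition}

By Matlis duality, $u\otimes t\ne0$ exactly when $1\mapsto t$ splits. So $u\otimes T\simeq T/I_\infty$, and these definitions extend those of the introduction.

\section{Small Fontaine rings and valuations}

In this section we fix a tower $A_\bullet$ and compare $\lambda$ with a valuation. A bar denotes reduction modulo $\fm_A$, and $\bar A$ stands for $A_\infty/\fm_AA_\infty$. Thus $\lambda(\bar A)=1$.

\begin{Discussion}
The inverse limit of the rings $A_n/pA_n$ along Frobenius is the regular ring $B$. This is the small Fontaine ring of \cite[\S4]{Sh2}. Put $q=p^n$, and choose lifts $z_{n,i}\in A_n$ of $t_i^{1/q}$ with $z_{n,1}=\varpi_n$. They form a regular system of parameters of $(A_n,\fm_n)$, and
\begin{equation}
\label{frob}
\fm_AA_n=(z_{n,1}^q,\ldots,z_{n,d}^q)=(a^q\mid a\in\fm_n).
\end{equation}
Indeed, all three ideals contain $p$, and modulo $p$ they are generated by the maximal ideal of $B$. Note that the last description involves no coordinates.

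By \eqref{frob}, the initial forms of the $z_{0,i}$ in $\operatorname{gr}A_n$ span the same space as those of the $z_{n,i}^q$. So $\operatorname{gr}A$ embeds in $\operatorname{gr}A_n$ with degrees multiplied by $q$, and the extension is free of rank $\dim_kA_n/\fm_AA_n=[K_n:K_0]$, where $K_n$ is the fraction field of $A_n$. Hence the functions $q^{-1}\operatorname{ord}_{\fm_n}$ glue to a valuation $v$ on $\bigcup K_n$. The ramification index times the residue degree equals $[K_n:K_0]$, so $v$ is the only extension of $v|_{K_0}$.

Let $\cO$ be the valuation ring of a completed algebraic closure of $(\bigcup K_n,v)$. It is a perfectoid $A_\infty$-algebra with $\fm_A\cO=\varpi_0\cO$ and $v(\varpi_n)=p^{-n}$. A matrix $\Psi$ over $\cO$ with $a$ rows has a Smith normal form. We call the values $\gamma_1\le\cdots\le\gamma_a\le\infty$ of its diagonal entries, padded with $\infty$ if necessary, the \textit{exponents} of $\Psi$. Thus $\gamma_1+\cdots+\gamma_j$ is the least value of a $j\times j$ minor. Put
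$$
\partial(\Psi)=\sum_{i=1}^a\min(\gamma_i,1).
$$
This is the usual real-valued length of $\coker\Psi\otimes\bar\cO$. So it makes sense for matrices over $\bar\cO$ or $\bar A$, and $\partial(\Psi)\le\partial(\Psi\Psi')\le\partial(\Psi)+\partial(\Psi')$.
\end{Discussion}

\begin{Lemma}
\label{det}
For every matrix $\Psi$ over $\bar A$, we have $\lambda(\coker\Psi)\le\partial(\Psi)$.
\end{Lemma}

\begin{proof}
Lift $\Psi$ to some $A_n$. Suppose that it has $a$ rows and exactly $j$ exponents smaller than $1$. Choose a $j\times j$ submatrix $\Phi$ with $v(\det\Phi)=\gamma_1+\cdots+\gamma_j$. The other rows contribute at most $a-j$ to $\lambda(\coker\Psi)$. So it is enough to show that $Y=\coker(\Phi:A_n^j\to A_n^j)$ satisfies $\ell_{A_n}(Y/\fm_AY)\le q^dv(\det\Phi)$.

Replace $A_n$ by $A_n[X]_{\fm_nA_n[X]}$. This preserves lengths, orders and \eqref{frob}, and makes the residue field infinite. Choose a regular system of parameters $l_1,\ldots,l_d$ such that $\det\Phi$ keeps its order modulo $(l_2,\ldots,l_d)$. Then $Y/(l_2,\ldots,l_d)Y$ has length $qv(\det\Phi)$. Hence $Y/(l_2^q,\ldots,l_d^q)Y$ has length at most $q^dv(\det\Phi)$, and it surjects onto $Y/\fm_AY$ by \eqref{frob}.
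\end{proof}

Let $0\ne g\in A$, and let $\fd\subseteq A_\infty$ be as in Theorem~\ref{BS}. Since $g\in\fd$ and $\fd\subseteq\fd^2+p^NA_\infty$ for all $N$, we have $\inf v(\fd)=0$. By Lemma~\ref{det}, $\lambda(A_\infty/(\fm_A^N,h))\le\ell(A/\fm_A^N)v(h)$. Therefore \textit{a torsion module killed by a power of $\fd$ is null}.

For the rest of this section, $R$ is a reduced finite torsion free $A$-algebra of rank $D$, so it is a finite product of admissible rings. Put $T=(R\otimes_AA_\infty)_{\perfd}$. Choose $0\ne g\in A$ such that $R[1/g]$ is \'etale over $A[1/g]$. After replacing $g$ by a power, there is an element $\xi_0=\sum r_i\otimes r_i'\in R\otimes_AR$, killed by the diagonal ideal, with $\mu(\xi_0)=g$.

The set $\Sigma$ of $A$-algebra maps $R\to\cO$ has $D$ elements, and each extends uniquely to an $A_\infty$-algebra map $\sigma:T\to\cO$. The map $\cO\otimes_AR\to\cO^\Sigma$ is bijective after inverting $p$. By Theorem~\ref{BS}(1),(2) and the equality $\fm_\cO^2=\fm_\cO$, for every $\fm_A$-primary ideal $\fa$ the map
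\begin{equation}
\label{ev}
\ev=(\sigma)_{\sigma\in\Sigma}:\ \cO\otimes_{A_\infty}T/\fa T\longrightarrow(\cO/\fa\cO)^\Sigma
\end{equation}
has kernel and cokernel killed by $\fm_\cO$.

For the towers of the introduction, the nullity statement above and versions of Lemma~\ref{isogeny} and Proposition~\ref{CM} are in~\cite{CLMST}. We include proofs, since we need all towers.

\begin{Lemma}
\label{isogeny}
For every $N$, the image of $R\otimes_AA_\infty$ in $T/p^NT$ contains $g^2(T/p^NT)$.
\end{Lemma}

\begin{proof}
We claim that $(t\otimes1-1\otimes t)\xi_0=0$ in the perfectoid ring $T\widehat\otimes_{A_\infty}T$ for all $t\in T$. It suffices to check this after mapping to a perfectoid domain. There either $\xi_0$ vanishes, or the two maps from $T$ agree on $R$ and hence on $T$. This proves the claim. Now use \eqref{dual} with $h=g$. Modulo $p^N$ we get
$$
\sum_{i,j}r_i\,\varphi_j(r_i'tc_j)=\sum_{i,j}r_itc_j\,\varphi_j(r_i')=gt\sum_ir_ir_i'=g^2t,
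$$
and the left side comes from $R\otimes_AA_\infty$.
\end{proof}

\begin{Lemma}
\label{basis}
For every $0<\epsilon<1$, there are $A_\infty$-linear maps $\alpha:A_\infty^D\to T$ and $\beta:T\to(A_\infty/p)^D$ with $\partial(\beta\alpha)<\epsilon$.
\end{Lemma}

\begin{proof}
Since $\fm_\cO$ kills the cokernel of \eqref{ev}, the Cauchy--Binet formula gives $y_1,\ldots,y_D\in T$ with $v(\det(\sigma y_i))<\epsilon/2$. They define $\alpha$. Take $h\in\fd$ with $Dv(h)<\epsilon/2$. By \eqref{dual}, $h\sigma(y_i)\equiv\sum_j\varphi_j(y_i)\sigma(c_j)$ modulo $p$. By Cauchy--Binet again, some $D$ of the $\varphi_j$ satisfy $v(\det(\varphi_j(y_i)))<\epsilon$. They define $\beta$.
\end{proof}

\begin{Proposition}
\label{CM}
Suppose that $(R,\fm,\kappa)$ is local. Let $A'\subseteq R$ be any regular local subring over which $R$ is finite.
\begin{enumerate}
\item[$\mathrm{(1)}$]
For every $A'$-module $X$ of finite length, $\operatorname{Tor}_1^{A'}(X,T)$ is null, and $\lambda(X\otimes_{A'}T)=\ell_{A'}(X)\lambda(T/\fm_{A'}T)$.
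\item[$\mathrm{(2)}$]
$L_{A_\bullet}(R/\fm_{A'}R)\le e(\fm_{A'}R)$.
\item[$\mathrm{(3)}$]
$\lambda(\bar T)=D$. Equivalently, equality holds in $\mathrm{(2)}$ for $A'=A$.
\end{enumerate}
In particular, $0<L_{A_\bullet}(M)<\infty$ for every nonzero $M$ of finite length.
\end{Proposition}

\begin{proof}
$(1)$: If $pt=0$, then \eqref{dual} gives $\fd t\subseteq p^{N-1}T$ for all $N$, so $\fd t=0$. Multiplication by $h\in\fd$ on $T/pT$ factors through a flat $A/pA$-module, so $\fd$ kills $H^i_\fm(T/pT)$ for $i<d-1$. The triangle for multiplication by $p$ on $T$ shows that, for $i<d$, the kernel of $p$ on $H^i_\fm(T)$ is null. Hence $H^i_\fm(T)$ is null for $i<d$. Let $\underline y$ be a regular system of parameters of $A'$. The spectral sequence $H_j(\underline y;H^i_\fm(T))\Rightarrow H_{j-i}(\underline y;T)$ shows that $H_1(\underline y;T)=\operatorname{Tor}_1^{A'}(A'/\fm_{A'},T)$ is null. Now use induction on the length of $X$.

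$(2)$: We first show that $\lambda(\bar T)<\infty$. Take a parameter ideal $\fa\subseteq A$ with $g^2\notin\fa$. The socle of $A/\fa$ is generated by a multiple of $g^2$. Multiplication by this element is a map $\bar T\to g^2(T/\fa T)$, with null kernel by (1). By Lemma~\ref{isogeny}, $\lambda(\bar T)\le\ell_A(R/\fa R)$.

Now put $J=\fm_{A'}R$. By (1) and Lemma~\ref{isogeny},
$$
\ell(A'/\fm_{A'}^s)\,\lambda(T/JT)=\lambda(T/J^sT)\le\ell_A(R/J^s)+\ell_R\big(R/(J^s,g^2)\big)\lambda(\bar T).
$$
The last term grows at most like $s^{d-1}$. Divide by $s^d/d!$ and let $s\to\infty$.

$(3)$: By (2), $\lambda(\bar T)\le[\kappa:k]e(\fm_AR)=D$. By Lemmas~\ref{det} and~\ref{basis}, the image of $\bar\beta\bar\alpha$, which is a subquotient of $\bar T$, has normalized length greater than $D-\epsilon$.
\end{proof}

By taking products, $\lambda(\bar T)=D$ holds without assuming that $R$ is local. So the maps of Lemma~\ref{basis} satisfy
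\begin{equation}
\label{ab}
\lambda(\coker\bar\alpha)<\epsilon,\qquad\lambda(\ker\bar\beta)<\epsilon.
\end{equation}

\begin{Proposition}
\label{core}
Let $\Theta:\bar A^m\to\bar T^r$ be $A_\infty$-linear. Let $\Theta^\Sigma:\bar\cO^m\to\bigoplus_\sigma\bar\cO^r$ be obtained by tensoring with $\cO$ and composing with $\ev$. Then $\lambda(\coker\Theta)\le\partial(\Theta^\Sigma)$.
\end{Proposition}

\begin{proof}
Take $\alpha,\beta$ as in Lemma~\ref{basis}, and $c\in\fm_\cO$ with $Dv(c)<\epsilon$. Since $c\in\fm_\cO^2$, multiplication by $c$ on $\cO\otimes\bar T$ factors through $\ev$. Thus $c\beta=H\circ\ev$ for a $D\times D$ matrix $H$ over $\bar\cO$, and $\partial(H)\le\partial(c\beta\alpha)<2\epsilon$. It follows that
$$
\partial(\beta^{\oplus r}\Theta)\le\partial(H^{\oplus r}\Theta^\Sigma)\le2r\epsilon+\partial(\Theta^\Sigma).
$$
By Lemma~\ref{det}, $\lambda(\im\Theta)\ge\lambda(\im\beta^{\oplus r}\Theta)\ge rD-2r\epsilon-\partial(\Theta^\Sigma)$. Since $\lambda(\bar T^r)=rD$ and $\epsilon$ is arbitrary, the claim follows.
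\end{proof}

We also need to compare the maps $\sigma$ with one another.

\begin{Definition}
The pair $(R,A_\bullet)$ is \textit{stable} if, for all $n\ge0$, the ring $R\otimes_AA_n$ is a domain and each valuation $v\circ\sigma$ of the fraction field of $R$ has only one extension to the fraction field of $R\otimes_AA_n$.
\end{Definition}

\begin{Lemma}
\label{stable}
For $n\gg0$ and every minimal prime $\fp$ of $R\otimes_AA_n$, the pair $((R\otimes_AA_n)/\fp,A_{n+\bullet})$ is stable.
\end{Lemma}

\begin{proof}
Count the extensions of $v|_{K_n}$ to the field factors of $R\otimes_AK_n$. There are at most $D$ of them. Each extends to every factor of $R\otimes_AK_{n+1}$ lying over its own field, and all these extensions restrict to $v$ on $K_{n+1}$. So the count is nondecreasing in $n$. Once it is constant, no factor and no valuation splits further.
\end{proof}

\begin{Proposition}
\label{Izumi}
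If $(R,A_\bullet)$ is stable, there is a constant $C\ge1$ such that $v(\tau f)\le Cv(\sigma f)$ for all $f\in T$ and $\sigma,\tau\in\Sigma$.
\end{Proposition}

\begin{proof}
The valuations $v\circ\sigma$ extend $\operatorname{ord}_{\fm_A}$, so Theorem~\ref{Rees} gives a constant $C$ that works on $R$. For $f\in R\otimes_AA_n$, the norm $\mathrm N(f)$ lies in $R$, and stability gives $v(\sigma\mathrm N(f))=[K_n:K_0]\,v(\sigma f)$. So the same $C$ works on every $R\otimes_AA_n$.

Let $f\in T$ with $v(\sigma f)<\infty$, and let $s\ge1$. By Lemma~\ref{isogeny}, $g^2f^s$ is congruent modulo any given power of $p$ to an element of some $R\otimes_AA_n$. Taking this power large, we get $v(\tau(g^2f^s))\le Cv(\sigma(g^2f^s))$. Divide by $s$ and let $s\to\infty$.
\end{proof}

\section{Nearly free modules and a length criterion}

The following notion is an Artinian counterpart of the lim Cohen--Macaulay sequences of Bhatt, Hochster and Ma~\cite{BHM}.

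\begin{Definition}
Let $\eta>0$. A nonzero finitely generated module $V$ over an Artinian local ring is \textit{$\eta$-free} if $V=F\oplus V'$, where $F$ is free of some rank $\rho$ and $V'$ is generated by at most $\eta\rho$ elements.
\end{Definition}

Every tower produces such modules over every regular subring.

\begin{Proposition}
\label{exist}
Let $A_\bullet$ be a tower under an admissible domain $S$, and put $T=T(S)$. Let $A'\subseteq S$ be a regular local subring over which $S$ is finite, and let $\fb$ be a parameter ideal of $A'$. Then there are nonzero finitely generated $S/\fb S$-modules $V_j$ such that
$$
\lim_{j\to\infty}\frac{\ell_S(X\otimes_SV_j)}{\ell_S(V_j)}=\frac{\lambda(X\otimes_ST)}{\lambda(T/\fb T)}
$$
for every finitely generated $S/\fb S$-module $X$. For each $\eta>0$, the module $V_j$ is $\eta$-free over $A'/\fb$ when $j\gg0$.
\end{Proposition}

\begin{proof}
Put $\Lambda=(S/\fb S)\otimes_AA_\infty$. Both $\Lambda$ and $T/\fb T$ have finite normalized length. Choose a $\Lambda$-linear map $\Lambda^m\to T/\fb T$ whose cokernel has normalized length less than $1/j$. In its kernel $Y$, choose a finitely generated submodule $Y_0$ with $\lambda(Y/Y_0)<1/j$. As $\Lambda^m/Y_0$ is finitely presented, it has the form $V_j\otimes_{A_n}A_\infty$ for some $n$ and some finitely generated $(S/\fb S)\otimes_AA_n$-module $V_j$. The map $V_j\otimes_{A_n}A_\infty\to T/\fb T$ is a $2/j$-isomorphism, so $V_j\ne0$ after we discard finitely many $j$. The number $\lambda(X\otimes_SV_j\otimes_{A_n}A_\infty)$ is $\ell_S(X\otimes_SV_j)$ times a factor independent of $X$. This gives the limit.

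Let $l=\ell(A'/\fb)$, and let $n_j$ be the minimal number of generators of $V_j$ over $A'$. Taking $X=S/\fm_{A'}S$ and using Proposition~\ref{CM}(1), we find that $\ell_{A'}(V_j)/n_j\to l$. Write $V_j=F\oplus V'$ over $A'/\fb$, where $F$ is free and $V'$ has no nonzero free summand, and let $n_j'$ be the minimal number of generators of $V'$. Since $A'/\fb$ is self-injective, its socle kills $V'$. Hence $\ell_{A'}(V_j)\le ln_j-n_j'$, and so $n_j'/n_j\to0$.
\end{proof}

Conversely, nearly free modules compute normalized length, whatever their origin.

\begin{Theorem}
\label{criterion}
Let $(R,A_\bullet)$ be a stable pair, put $T=T(R)$, and fix an $A$-embedding $\bigcup A_n\subseteq R^+$. Let $\fa$ be a parameter ideal of $A$, let $M$ be a finitely generated $R/\fa R$-module, and let $\delta>0$. Then there exist $n$, $\eta>0$, and a finite extension $R\subseteq S_0\subseteq R^+$ containing $A_n$, such that
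$$
\left|\frac{\ell_R(M\otimes_RV)}{\ell_R(V)}-\frac{\lambda(M\otimes_RT)}{\lambda(T/\fa T)}\right|<\delta
$$
for every finitely generated $S_0/\fa S_0$-module $V$ that is $\eta$-free over $A_n/\fa A_n$.
\end{Theorem}

\begin{proof}
We shall construct a map from $V\otimes_{A_n}A_\infty$ to a direct sum of copies of $T/\fa T$ with small kernel and cokernel. Let $D$, $\Sigma$, $\fd$ and $C$ be as in Section 3.

\smallskip
\textit{Step 1: the choice of $n$, $\eta$ and $S_0$.}
Take $h\in\fd$ of small value, and take $\xi\in T\otimes_{A_\infty}T/\fa T$ as in Theorem~\ref{BS}(3). Put $\xi_\sigma=(\sigma\otimes1)(\xi)\in\cO\otimes_{A_\infty}T/\fa T$. Then $\sigma(\xi_\sigma)=h$, and $y\xi_\sigma=\sigma(y)\xi_\sigma$ for all $y$ in this ring. Given $\tau\ne\sigma$ and $c\in\fm_\cO$, by \eqref{ev} there is a $y$ with $\sigma(y)=c$ and $\tau(y)=0$. Hence $c\,\tau(\xi_\sigma)=0$. It follows that $\fm_\cO$ kills $\xi_\sigma\xi_\tau=\tau(\xi_\sigma)\xi_\tau$ and, by \eqref{ev} again, that it kills $\sum\xi_\sigma-h$. Multiply $\xi$ and $h$ by $\varpi_j$ for a large $j$. We then have
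\begin{equation}
\label{idem}
\xi_\sigma^2=h\xi_\sigma,\qquad\xi_\sigma\xi_\tau=0\quad(\sigma\ne\tau),\qquad\sum_\sigma\xi_\sigma=h.
\end{equation}
The number $\epsilon=v(h)$ is positive and can be made as small as we wish. Assume $\epsilon<1/2$, and set $\eta=\epsilon$.

The $p$-adic completion of $R^+$ is a perfectoid $R\otimes_AA_\infty$-algebra. So there is a map $T/\fa T\to R^+/\fa R^+$, which we apply to the second factor of $\xi$. Tensor products commute with filtered colimits, and $A_\infty/\fa=\varinjlim A_n/\fa$. Hence, for suitable $n$ and $S_0$, the result comes from an element
$$
\xi=\sum a_i\otimes b_i\in T\otimes_{A_n}S_0/\fa S_0
$$
such that $(y\otimes1)\xi=(1\otimes y)\xi$ for all $y\in R$, and such that \eqref{idem} holds in $\cO\otimes_{A_n}S_0/\fa S_0$. These are finitely many conditions, because $R$ is finite over $A$.

Let $V=F\oplus V'$ be as in the statement, with $F=(A_n/\fa A_n)^\rho$, and let $\pi:V\to F$ be the projection. The map
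$$
\theta:V\to T\otimes_{A_n}F=(T/\fa T)^\rho,\qquad\theta(x)=\sum a_i\otimes\pi(b_ix),
$$
is linear over both $A_n$ and $R$. Let $\Gamma$ be a $\rho\times\rho$ matrix over $T$ lifting the matrix of $\theta|_F$. Write $V_\cO=\cO\otimes_{A_n}V$, and similarly for $F$ and $V'$. Modulo $\fa$, the matrix $\sigma(\Gamma)$ represents $\pi\xi_\sigma$ on $F_\cO$. The difference between $(\pi\xi_\sigma)^2$ and $\pi\xi_\sigma^2$ factors through $V'_\cO$. So \eqref{idem} gives
\begin{equation}
\label{matrix}
\sum_\sigma\sigma(\Gamma)\equiv h\cdot1,\qquad\sigma(\Gamma)^2\equiv h\,\sigma(\Gamma)+Z_\sigma\pmod{\varpi_0},
\end{equation}
where $Z_\sigma$ is a matrix over $\cO$ of rank at most $\epsilon\rho$.

\smallskip
\textit{Step 2: the matrices $\sigma(\Gamma)$ have nearly equal numbers of small exponents.}
Let $m_\sigma$ be the number of exponents of $\sigma(\Gamma)$ that are at most $\epsilon$. Then $\sigma(\Gamma)$ is the sum of a matrix of rank $m_\sigma$ and a matrix with entries in $h\fm_\cO$. By the first congruence in \eqref{matrix}, the former matrices add up to $h$ times an invertible matrix. Therefore $\sum m_\sigma\ge\rho$.

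Next we show that at most $\epsilon\rho$ exponents of $\sigma(\Gamma)$ lie in the open interval $(\epsilon,1-\epsilon)$. Write $\sigma(\Gamma)=U_1\Delta U_2$ with $U_1,U_2$ invertible and $\Delta$ diagonal. The second congruence becomes
$$
Z=\Delta X\Delta-h\Delta+\varpi_0Y,
$$
where $X=U_2U_1$ and $Y$ are matrices over $\cO$, and $Z$ has rank at most $\epsilon\rho$. Let $I$ index the exponents in $(\epsilon,1-\epsilon)$. The principal submatrices indexed by $I$ satisfy
$$
Z_I=h\Delta_I\big(h^{-1}X_I\Delta_I-1+\varpi_0(h\Delta_I)^{-1}Y_I\big).
$$
The matrix in parentheses is congruent to $-1$ modulo $\fm_\cO$. So $\det Z_I\ne0$, and $|I|\le\epsilon\rho$.

Now let $\sigma,\tau\in\Sigma$. Some $m_\sigma\times m_\sigma$ minor $f\in T$ of $\Gamma$ has $v(\sigma f)\le\epsilon\rho$. By Proposition~\ref{Izumi}, the first $m_\sigma$ exponents of $\tau(\Gamma)$ have sum at most $v(\tau f)\le C\epsilon\rho$. At least $m_\sigma-m_\tau-\epsilon\rho$ of them exceed $1/2$. Hence $m_\sigma-m_\tau\le(1+2C)\epsilon\rho$. Putting $r=\min m_\sigma\le\rho$, we conclude that
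\begin{equation}
\label{rank}
\rho-rD\le D(1+2C)\epsilon\rho.
\end{equation}

\smallskip
\textit{Step 3: one projection for all $\sigma$.}
For each $\sigma$, choose $r$ columns of $\sigma(\Gamma)$, forming a matrix $\Gamma_\sigma$ that has a maximal minor of value at most $r\epsilon$. For an $r\times\rho$ matrix $P$ of indeterminates, let $G(P)=\prod_\sigma\det(P\Gamma_\sigma)$. This polynomial has degree at most $D$ in each variable. By Gauss's lemma, it has a coefficient of value at most $Dr\epsilon$.

The pairwise differences of $\varpi_j,\ldots,\varpi_{j+D}$ have value at most $p^{-j}$. By Lagrange interpolation, some matrix $P$ with entries among these $D+1$ elements satisfies $v(G(P))\le Dr\epsilon+r\rho Dp^{-j}$. Taking $j$ large, we obtain a matrix $P$ over $A_\infty$ with
$$
\sum_\sigma\partial\big(P\sigma(\Gamma)\big)\le(Dr+1)\epsilon.
$$

\smallskip
\textit{Step 4: the comparison.}
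Put $V_\infty=V\otimes_{A_n}A_\infty$. Extending $\theta$ linearly and composing with $P$ gives an $R\otimes_AA_\infty$-linear map $\Theta:V_\infty\to(T/\fa T)^r$. After tensoring with $\cO$ and applying $\ev$, it becomes
$$
V_\cO\to\bigoplus_\sigma(\cO/\fa\cO)^r,\qquad x\mapsto(P\pi\xi_\sigma x)_\sigma.
$$
For $y\in F_\cO$, by \eqref{idem} the element $x=\xi_\tau y$ maps to $hP\tau(\Gamma)y$ in the summand $\tau$, and to zero in the others. Apply Proposition~\ref{core} to $\bar\Theta$, composed with a surjection from a free module onto $\bar V_\infty$. This gives $\lambda(\coker\bar\Theta)\le(2Dr+1)\epsilon$. With $l=\ell(A/\fa)$, it follows that $\lambda(\coker\Theta)\le3Dl\epsilon\rho$.

We have $l\rho\le\lambda(V_\infty)\le(1+\epsilon)l\rho$, and $\lambda(T/\fa T)=lD$ by Proposition~\ref{CM}. Since
$$
\lambda(\ker\Theta)=\lambda(V_\infty)-rlD+\lambda(\coker\Theta),
$$
the inequality \eqref{rank} shows that $\Theta$ is a $c\epsilon\rho$-isomorphism, where $c$ depends only on $C$, $D$ and $l$. Thus, for a constant $c'$ that depends in addition only on $M$,
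$$
|\lambda(V_\infty)-r\lambda(T/\fa T)|\le c\epsilon\rho,\qquad|\lambda(M\otimes_RV_\infty)-r\lambda(M\otimes_RT)|\le c'\epsilon\rho.
$$
Lengths of $S_0$-modules over $R$ and over $A_n$ are proportional, so
$$
\frac{\lambda(M\otimes_RV_\infty)}{\lambda(V_\infty)}=\frac{\ell_R(M\otimes_RV)}{\ell_R(V)}.
$$
As $\lambda(V_\infty)\ge\rho$, the theorem follows when $\epsilon$ is chosen small enough in Step 1.
\end{proof}

\section{Proofs of the main theorems}

The first main theorem is contained in the following statement.

\begin{Theorem}
\label{main1}
Let $A_\bullet$ be a tower under an admissible ring $(R,\fm,\kappa)$. The following numbers are independent of $A_\bullet$:
\begin{enumerate}
\item[$\mathrm{(1)}$]
$L_{A_\bullet}(M)$, for every $R$-module $M$ of finite length;
\item[$\mathrm{(2)}$]
$\lambda(u\otimes T)/[\kappa:k]$, for every $\fm$-power torsion $R$-module $Y$ and every $u\in Y$, where $u\otimes T\subseteq Y\otimes_RT$.
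\end{enumerate}
In particular, $s_{A_\bullet}(R)$ is independent of $A_\bullet$.
\end{Theorem}

\begin{proof}
$(1)$: The map from $R$ to the product of its quotients by minimal primes is bijective after inverting a nonzero element of $A$. By Theorem~\ref{BS}(2), $L_{A_\bullet}(M)$ is the sum of the corresponding numbers for the modules $M/\fp M$ over the rings $R/\fp$. So we may assume that $R$ is a domain.

For a finite extension $R\subseteq S\subseteq R^+$ and a tower under $S$, consider the function $M\mapsto\lambda(M\otimes_RT(S))$ on $R$-modules of finite length. We claim that the functions $F_1,F_2$ attached to any two stable pairs $(S_1,A^1_\bullet)$, $(S_2,A^2_\bullet)$ are proportional.

Fix $M$, and choose parameter ideals $\fa_i\subseteq A^i$ that kill $M\otimes_RS_i$ and $\kappa\otimes_RS_i$. Given $\delta>0$, apply Theorem~\ref{criterion} to these two modules, for $i=1,2$. Choose a finite extension $S\subseteq R^+$ of $R$ containing all the resulting rings $S_0$. Choose any tower under $S$, with normalized length $\lambda'$, ring $T'=T(S)$, and function $F'$. Proposition~\ref{exist}, applied to this tower and to the regular subrings $A^i_n\subseteq S$, supplies modules to which Theorem~\ref{criterion} applies. Passing to the limit, we get
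$$
\left|\frac{F'(X)}{\lambda'(T'/\fa_iT')}-\frac{F_i(X)}{b_i}\right|\le\delta\qquad(X=M,\kappa;\ \ i=1,2),
$$
where $b_i$ is the normalized length of $T(S_i)/\fa_iT(S_i)$ for the tower $A^i_\bullet$. The numbers $F_i(\kappa)/b_i$ are positive and do not depend on $\delta$. So $F'(M)/F'(\kappa)$ can be made arbitrarily close to both $F_1(M)/F_1(\kappa)$ and $F_2(M)/F_2(\kappa)$. These two ratios are therefore equal, which proves the claim.

Now let $A_\bullet$ be any tower under $R$, and take $n$ as in Lemma~\ref{stable}. The ring $R\otimes_AA_n$ is reduced, being torsion free and generically \'etale over $A_n$. Its perfectoidization for the tower $A_{n+\bullet}$ is $T(R)$, and its quotients by minimal primes embed in $R^+$ over $R$. As in the first paragraph, $L_{A_\bullet}$ is a positive linear combination of functions attached to stable pairs. Hence, for two towers under $R$, we have $L_{A_\bullet}=cL_{A'_\bullet}$ with $c>0$. By Proposition~\ref{CM},
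$$
L_{A_\bullet}(R/\fm_{A'}R)\le e(\fm_{A'}R)=L_{A'_\bullet}(R/\fm_{A'}R).
$$
Thus $c\le1$, and by symmetry $c=1$.

$(2)$: Write $Y$ as the directed union of the submodules $Y_j$ of finite length that contain $u$. The annihilator of $u\otimes1\in Y\otimes_RT$ is the union of the annihilators of $u\otimes1\in Y_j\otimes_RT$. So the number in question is $\inf_j\big(L_{A_\bullet}(Y_j)-L_{A_\bullet}(Y_j/Ru)\big)$, and (1) applies.
\end{proof}

Theorem~\ref{main1} allows us to compute the invariants at all primes containing $p$ from a single perfectoid ring.

\begin{Discussion}
\label{setup}
Let $\cA$ be as in Example~\ref{global}, and let $R$ be a reduced finite torsion free $\cA$-algebra of rank $D$. This includes the rings in the second main theorem. Put $T=(R\otimes_\cA\cA_\infty)_{\perfd}$. Let $Q\in V(p)$ lie over $\fq\subseteq\cA$. The ring $R\otimes_\cA\widehat{\cA_\fq}$ is torsion free and generically \'etale over $\widehat{\cA_\fq}$, so its factor $\widehat{R_Q}$ is admissible. We use the tower $\cA_n\otimes_\cA\widehat{\cA_\fq}$. By Theorem~\ref{BS}(1), the ring $T(R\otimes_\cA\widehat{\cA_\fq})$ agrees with $T_\fq$ modulo every power of $\fq$.

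For a module $Y$ over $\kappa(Q)\otimes_\cA\cA_\infty$, put $\lambda_Q(Y)=\lambda(Y)/[\kappa(Q):\kappa(\fq)]$. Let $N_n$ be the rank of $\cA_n$ over $\cA$. If $X$ is a finitely generated $\kappa(Q)\otimes_\cA\cA_n$-module, then
\begin{equation}
\label{dim}
\lambda_Q(X\otimes_{\cA_n}\cA_\infty)=N_n^{-1}\dim_{\kappa(Q)}X.
\end{equation}
We have $\lambda_Q(\kappa(Q)\otimes_\cA T)=D$. By Theorem~\ref{main1},
$$
e_{\perfd}(R_Q)=\lambda_Q(\kappa(Q)\otimes_RT),\qquad s_{\perfd}(R_Q)=\lambda_Q(u_Q\otimes T_\fq),
$$
where $u_Q$ generates the socle of the injective hull $E_Q$ of $\kappa(Q)$ over $R_Q$. A matrix $\Psi$ over $R\otimes_\cA R$ defines a map between finite direct sums of copies of $\kappa(Q)\otimes_\cA T$. We write $\rk_Q(\Psi)$ for $\lambda_Q$ of its image.
\end{Discussion}

\begin{Lemma}
\label{lsc}
The function $Q\mapsto\rk_Q(\Psi)$ is lower semicontinuous on $V(p)$.
\end{Lemma}

\begin{proof}
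Let $\Psi$ have size $a\times b$. For $\cA_\infty$-linear maps $\alpha:\cA_\infty^D\to T$ and $\beta:T\to(\cA_\infty/p)^D$, the composite $\beta^{\oplus a}\Psi\alpha^{\oplus b}$ is a matrix over $(R\otimes_\cA\cA_n)/p$ for some $n$. Let $f(Q)$ be $\lambda_Q$ of its image at $Q$. Then $f(Q)\le\rk_Q(\Psi)$ for all $Q$. By \eqref{dim}, $N_nf(Q)$ is the rank at $Q$ of a map of finite free $R/pR$-modules. So $f$ is lower semicontinuous.

Fix $Q$ and $0<\epsilon<1$. The proof of Lemma~\ref{basis} at $\fq$ can be carried out with global data. Indeed, the $y_i$ matter only modulo $\fq$ and up to units, so they can be taken in $T$. The ideal $\fd\subseteq\cA_\infty$ has elements of arbitrarily small value, by the same argument as before, and \eqref{dual} holds over $\cA_\infty$. We obtain global maps $\alpha,\beta$ that satisfy \eqref{ab} at $\fq$. For them, $f(Q)\ge\rk_Q(\Psi)-(a+b)\epsilon$. Hence $\rk_Q(\Psi)$ is a supremum of lower semicontinuous functions.
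\end{proof}

We can now prove the second main theorem.

\begin{Theorem}
Let $R$ be as in Discussion~\ref{setup}, and let $Q$ range over $V(p)$.
\begin{enumerate}
\item[$\mathrm{(1)}$]
$Q\mapsto e_{\perfd}(R_Q)$ is upper semicontinuous.
\item[$\mathrm{(2)}$]
$Q\mapsto s_{\perfd}(R_Q)$ is lower semicontinuous at every $Q$ such that $R_Q$ is Gorenstein.
\item[$\mathrm{(3)}$]
If $R$ is complete local, then $s_{\perfd}(R_Q)\ge s_{\perfd}(R)$.
\end{enumerate}
\end{Theorem}

\begin{proof}
$(1)$: Let $\Psi$ be a row of generators of the diagonal ideal $I\subseteq R\otimes_\cA R$. Its cokernel on $\kappa(Q)\otimes_\cA T$ is $\kappa(Q)\otimes_RT$. So $e_{\perfd}(R_Q)=D-\rk_Q(\Psi)$, and Lemma~\ref{lsc} applies.

$(2)$: Let $E_\fq$ be the injective hull of $\kappa(\fq)$ over $\cA_\fq$. Then $\Hom_\cA(R,E_\fq)$ is the direct sum of the $E_Q$ with $Q$ over $\fq$. We may take for $u_Q$ the map given by a nonzero $\kappa(\fq)$-linear functional $\psi:\kappa(Q)\to\kappa(\fq)$. Each element $\zeta=\sum r_i\otimes r_i'$ killed by $I$ defines an $R$-linear map
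$$
\zeta_*:\Hom_\cA(R,E_\fq)\to E_\fq\otimes_\cA R,\qquad f\mapsto\sum f(r_i)\otimes r_i'.
$$
Let $\bar\zeta$ be the image of $\zeta$ in $\kappa(Q)\otimes_\cA T$. Then $\zeta_*\otimes T$ sends $u_Q\otimes1$ to the image of $(\psi\otimes1)(\bar\zeta)$ under $\kappa(\fq)\otimes_\cA T\to E_\fq\otimes_\cA T$. This last map has null kernel by Proposition~\ref{CM}(1). Every functional on $\kappa(Q)$ is an $R_\fq$-multiple of $\psi$, and $I\bar\zeta=0$. Hence $(\psi\otimes1)(\bar\zeta)$ and $\bar\zeta$ have the same annihilator in $T_\fq$, and $T_\fq\bar\zeta=(\kappa(Q)\otimes_\cA T)\bar\zeta$. It follows that
$$
s_{\perfd}(R_Q)\ge\rk_Q(\zeta)\qquad\text{for all }Q,
$$
with equality if $\zeta_*$ is split injective on $E_Q$.

Suppose that $R'=\widehat{R_Q}$ is Gorenstein, and put $A'=\widehat{\cA_\fq}$. Then $R'$ is free over $A'$. The annihilator of the diagonal ideal of $R'\otimes_{A'}R'$ is $\Hom_{R'}(\Hom_{A'}(R',A'),R')\simeq R'$, and any generator induces an isomorphism $E_Q\simeq E_\fq\otimes_{A'}R'$. The annihilator of $I$ commutes with flat base change, so some global $\zeta$ maps to such a generator. For this $\zeta$, equality holds at $Q$, and Lemma~\ref{lsc} gives the assertion.

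$(3)$: Fix $y_1,\ldots,y_m\in T$, and let $Y_n$ be the $R\otimes_\cA\cA_n$-submodule that they generate. Let $a_n(Q)$ be the dimension of the $\kappa(Q)$-span of $u_Q\otimes Y_n$ in $E_Q\otimes_RT$. By \eqref{limit} and \eqref{dim}, $s_{\perfd}(R_Q)$ is the supremum, over all choices of the $y_i$, of $\lim_na_n(Q)/N_n$. So it suffices to show that $a_n(Q)\ge a:=a_n(\fm)$.

Choose $a$ elements of $Y_n$ that give a basis of $u_\fm\otimes Y_n$. They define a map $R^a\to T$. After tensoring with $E_\fm$, it is injective on the socle, and hence injective. Since $R$ is complete, Matlis duality shows that $R^a\to T$ splits. It therefore stays injective after tensoring with $E_Q$, which gives $a_n(Q)\ge a$.
\end{proof}

\section{Concluding remarks}

Theorem~\ref{main1} also removes the parameters from the related invariants in the literature. The perfectoid rational signature and relative rational signature of~\cite{CLMST} are defined from differences of perfectoid Hilbert--Kunz multiplicities, so part (1) applies to them. The signature of a pair $(R,\Delta)$ is defined in~\cite{Pairs} by means of a finite extension $S$ on which $\Delta$ pulls back to an integral divisor. Up to the factor $1/\operatorname{rank}_RS$, it is the normalized colength of the ideal of those $t\in T(S)$ for which $R\to T(S)\otimes_SS(\Delta)$, $1\mapsto t\otimes1$, is not pure. Apply part (2) over $S$ to the module $S(\Delta)\otimes_RE$ and its element $1\otimes u$. This shows that the perfectoid signature of a pair is independent of $A$ and $\underline x$, which was left open in~\cite{Pairs}.

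Theorem~\ref{criterion} gives a description of these numbers in which no perfectoid ring appears. For a stable pair we have $\lambda(T/\fa T)=[\kappa:k]e(\fa R)$. So, if $J\supseteq\fa R$, then $e_{\perfd}(J)$ is approximated to any given accuracy by
$$
e(\fa R)\cdot\frac{\ell_R(V/JV)}{\ell_R(V)},
$$
where $V$ is any finitely generated module over a sufficiently large finite extension of $R$ that is killed by $\fa$ and is sufficiently close to free over a suitable $A_n/\fa A_n$. Such modules exist by Proposition~\ref{exist}.

We have not proved that perfectoid signature is lower semicontinuous at points that are not Gorenstein. Our argument uses a global element $\zeta$ that accounts for all splittings at the given point. To extend it, one would need to approximate the splittings that exist over $\widehat{R_Q}$ by global ones, with an error of small normalized length.

\end{document}
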